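\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{An exact Poisson formula for resonances in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study the wave trace of a compactly supported perturbation of the Laplacian on $\R^n$, with $n\ge2$ even, and express it exactly through the resonances on all sheets of the logarithmic plane. As in Zworski's paper \cite{Zw98}, whose main theorem we improve, potentials, obstacles and metrics are treated together in the black box framework of Sj\"ostrand and Zworski \cite{SZ91}.

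The hypotheses are those of \cite{Zw98}. Let $B_0$ be a ball centred at the origin, and let $\one_0,\one_\infty$ be the projections onto the summands of a Hilbert space
\[
\cH=\cH_0\oplus L^2(\R^n\setminus B_0).
\]
The operator $P$ is self-adjoint on $\cH$, its domain $\cD$ contains the $H^2$ functions vanishing near $\overline{B_0}$, and
\begin{equation}\label{bb}
\begin{gathered}
\one_\infty\cD\subset H^2(\R^n\setminus B_0),\qquad \one_\infty P=-\Delta\one_\infty,\qquad P\ge -C,\\
\one_0(P+i)^{-k}\ \text{ is of trace class for some }k.
\end{gathered}
\end{equation}
By interpolation there is $d\ge n$ such that the singular values satisfy
\begin{equation}\label{d}
\mu_j\big(\chi(P+i)^{-1}\big)=O(j^{-2/d}),\qquad \chi\in C_c^\infty(\R^n),\quad \chi=1\text{ near }\overline{B_0}.
\end{equation}
For smooth obstacles, smooth metrics and bounded potentials one can take $d=n$.

The resolvent $R(\kappa)=(P+\kappa^2)^{-1}:\cH_{\rm comp}\to\cD_{\rm loc}$ continues meromorphically from $|\arg\kappa|<\pi/2$ to the logarithmic plane $\Lambda$. (In the notation of \cite{Zw98}, $\kappa=i\lambda$.) Its poles are the \emph{resonances}. The multiplicity $m(\kappa)$ is the rank of the polar part, that is, the dimension of the sum of the ranges of its coefficients. The \emph{wave trace} is the even distribution
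\[
u(t)=2\tr\big(\cos t\sqrt P-\one_\infty\cos t\sqrt{-\Delta}\,\one_\infty\big)-2\tr\big(\one_{B_0}\cos t\sqrt{-\Delta}\,\one_{B_0}\big).
\]
Let $S(\lambda)$ be the scattering matrix and $\sigma=\frac1{2\pi i}\log\det S$. The Birman--Krein formula, proved for black boxes by Christiansen \cite{Ch98}, reads
\begin{equation}\label{BK}
u(t)=\int_\R e^{it\lambda}\sigma'(|\lambda|)\,d\lambda+\sum_{\mu\in\sigma_{\rm pp}(P)\setminus\{0\}}2\cos t\sqrt\mu+m(0),
\end{equation}
with eigenvalues repeated according to multiplicity. As in \cite{Zw98}, this defines the constant $m(0)$.

For odd $n$ one has $u(t)=\sum m(\kappa)e^{\kappa|t|}$ when $t\neq0$. This is due, in growing generality, to Bardos, Guillot and Ralston \cite{BGR}, Melrose \cite{Me}, and Sj\"ostrand and Zworski \cite{SZ94}. For even $n$, after Sj\"ostrand's local formula \cite{Sj}, Zworski \cite{Zw98} proved that
\begin{equation}\label{Zw}
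u(t)=\sum_{\kappa\in\Lambda'}m(\kappa)e^{\kappa|t|}+m(0)+2\int_0^\infty\chi(\lambda)\sigma'(\lambda)\cos t\lambda\,d\lambda+v(t),\qquad t\ne0.
\end{equation}
Here $\Lambda'$ consists of the positive axis and a conic neighbourhood of the rays $\arg\kappa=\pm\pi/2$, and $\chi$ is a cutoff near $0$. The remainder $v$ is smooth for $t\neq0$ and rapidly decreasing, but is not identified. Christiansen \cite{Ch17} gave a formula for $t\ne0$ which uses the whole first nonphysical sheet. Its remainder is an integral of the logarithmic derivative of $\det S(e^{\pm i\pi}\lambda)$. Neither remainder is expressed through resonances.

To remove the remainder we replace the exponential series by its continuous analogue, Volterra's function $\nu(x)=\int_0^\infty x^s\,ds/\Gamma(s+1)$, which lives on $\Lambda$. The distributions
\[
T_s(t)=|t|^s/\Gamma(s+1)\in\cD'(\R)
\]
depend holomorphically on $s\in\C$, and $T_{-2}=T_{-4}=\dots=0$. Fix $\psi\in C^\infty(\R)$ equal to $1$ near $[-d,\infty)$ and to $0$ near $-\infty$, and put
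\[
\nu_\psi(\kappa,t)=\int_\R\psi(s)\,\kappa^s\,T_s(t)\,ds,\qquad \kappa\in\Lambda .
\]
The range $s<0$ plays the role of a Weierstrass convergence factor.

We also need the contribution of zero energy. Write $w_\pm=\log\lambda\pm i\pi/2$. We shall see that for small $\lambda>0$
\begin{equation}\label{low}
\det S(\lambda)=\frac{q(w_+)}{q(w_-)}\exp\sum_{k\ge1}(-\lambda^2)^k\big(r_k(w_+)-r_k(w_-)\big),
\end{equation}
where $q$ is a polynomial and the $r_k$ are rational functions with poles only at the zeros of $q$. Expansions of this kind go back to Vainberg \cite{Va}; see \cite{CD} for $n=2$. Since a periodic rational function is constant, \eqref{low} fixes $q$ up to a factor and each $r_k$ up to an additive constant. Set $g_0=q'/q$ and $g_k=r_k'+2kr_k$ for $k\geq1$. Define $Y_k\in\cD'(\R)$ from the partial fraction expansion of $g_k(w)$ by the substitutions
\[
w^j\mapsto\delta^{(j)}(s),\qquad (w-a)^{-j-1}\mapsto-\one_{s<0}\,s^je^{as}/j!\,,
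\]
and let $Y(s)=\sum_{k\ge0}Y_k(s+2k)$. The additive constants only change $Y$ by multiples of $\delta(s+2k)$, $k\ge1$, and these annihilate $T_s$.

\begin{thm}\label{main}
Let $n\ge2$ be even and let $P$ satisfy \eqref{bb}.

{\rm(i)} In $\cD'(\R)$, the origin included,
\begin{equation}\label{P1}
u(t)=\sum_{\kappa\in\Lambda}m(\kappa)\,\nu_\psi(\kappa,t)+m(0)+\big\la Y(s),\psi(s)T_s(t)\big\ra .
\end{equation}
The series converges absolutely on every test function.

{\rm(ii)} The resonances in $\Lambda$, with their multiplicities, determine the last term of \eqref{P1}. Hence they determine $u-m(0)$.

{\rm(iii)} The polynomial $q$ is constant if $n\ge6$, and also if $n=4$ and the cut-off resolvent stays bounded as $\kappa\downarrow0$. Whenever $q$ is constant,
\begin{equation}\label{P2}
u(t)=m(0)+\lim_{\epsilon\to0+}\sum_{\kappa\in\Lambda}m(\kappa)\int_\R\psi(s)\big(1-\one_{|\kappa|<1}\,\eta_\epsilon(s)\big)\kappa^s\,T_s(t)\,ds
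\end{equation}
in $\cD'(\R)$. Here $\eta_\epsilon(s)=\sum_{k\ge1}\eta((s+2k)/\epsilon)$, and $\eta\in C_c^\infty((-1,1))$ equals $1$ near $0$.
\end{thm}

The last term of \eqref{P1} involves only $q$ and finitely many $r_k$; for a suitable $\psi$, only those with $2k\le d$. When $q$ is constant and $t\neq0$, it is a finite combination of the functions $t^{-2k}\log^j|t|$. The exponentials in \eqref{Zw} are contained in $\nu_\psi$, as \eqref{fold} below shows. In contrast with odd dimensions, there is no ambiguity at $t=0$.

When $q$ is not constant, as for a planar Dirichlet obstacle \cite{CD}, the proof of (ii) is constructive but does not produce a series like \eqref{P2}. Some complication is unavoidable: we show at the end of Section~\ref{s:proof} that for $n=2$ no absolutely convergent series with a universal holomorphic kernel can represent $u$.

Section~\ref{s:app} contains two applications. The resonances determine all eigenvalues of the scattering matrix. Moreover, Vodev's upper bound on the number of resonances is attained, in a range of its parameters, by every nonzero real potential.

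\section{Proof of the trace formula}\label{s:proof}

Following \cite{GZ,Zw98}, we combine \eqref{BK} with a factorization of $\det S$. The use of $\log\kappa$ as a global variable goes back to S\'a Barreto \cite{SB} and Christiansen \cite{Ch19}, who treated potentials for which $\det S$, or a quotient of two such determinants, has few poles. We treat $\kappa^2$ and $\log\kappa$ as independent variables. For integer $\tau$, the determinants in (d) below appear in the work of Christiansen and Hislop \cite{CH10,CH16}. We write $\la x\ra=(1+|x|^2)^{1/2}$.

\begin{prop}\label{F}
There is an entire function $F(E,w)$ on $\C^2$, with $F(0,\cdot)\not\equiv0$, such that:
\begin{itemize}
\item[(a)] $F(\kappa^2,\log\kappa)$ vanishes to order exactly $m(\kappa)$ at each $\kappa\in\Lambda$;
\item[(b)] $\log|F(E,w)|\le C_{d'}\big(\la E\ra^{d'/2}+\log^n(2+|w|)\big)$ for every $d'>d$;
\item[(c)] $|F(E,w)|\le C_l\la w\ra^{Cl^{n-1}}$ for $|E|\le c\la w\ra^{-1/l}$ and $l=1,2,\dots$, with $c,C$ independent of $l$;
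\item[(d)] for $\tau\in\C$ and $\lambda>0$ outside a discrete set,
\[
\det\big(I+\tau(S(\lambda)-I)\big)=F(-\lambda^2,w_-+i\pi\tau)/F(-\lambda^2,w_-).
\]
\end{itemize}
\end{prop}

\begin{proof}
\emph{The determinant.} The free resolvent is $R_0(\kappa^2,\log\kappa)$, where
\[
R_0(E,w)=R_0(E,0)+wM(E):L^2_{\rm comp}\to H^2_{\rm loc}
\]
is entire. The kernel of $M(E)$ is $E^{n/2-1}$ times an entire function of $(E,x,y)$. We have $(-\Delta+E)R_0(E,w)=I$, and $M(E)(-\Delta+E)=0$ on $H^2_{\rm comp}$.

Choose radial $\chi_0,\chi_1,\chi_2\in C_c^\infty(\R^n)$ with $\chi_0=1$ near $\overline{B_0}$, and $\chi_{j+1}=1$ near a closed ball centred at $0$ containing $\supp\chi_j$. As in \cite{SZ91}, take $E_0\gg1$ and put
\[
Q(E,w)=(1-\chi_0)R_0(E,w)(1-\chi_1)+\chi_2(P+E_0)^{-1}\chi_1 .
\]
Then $(P+E)Q=I+K$, where $K=K_1+K_2$ and
\[
K_1(E)=\big((E-E_0)\chi_2-[\Delta,\chi_2]\big)(P+E_0)^{-1}\chi_1,\qquad K_2(E,w)=[\Delta,\chi_0]R_0(E,w)(1-\chi_1).
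\]
We let these operators act on the subspace $\cH_\rho$ of vectors supported in $|x|\le\rho$, with $\rho$ so large that it contains their ranges. Enlarging $\rho$ changes neither the determinants nor the spaces of polar parts used below. At $(E_0,w_0)$, $w_0=\frac12\log E_0$, both $K_1$ and $K_2$ have norm less than $1/2$. Hence $R(\kappa)=Q(I+K)^{-1}$ on $\cH_\rho$ when $(E,w)=(\kappa^2,\log\kappa)$.

Fix an integer $p>d$, let $L(E)=\sum_{j<p}(-K_1)^j$, and define
\[
D(E,w)=\det\big((I+K)L\big)=\det\big(I-(-K_1)^p+K_2L\big).
\]
The estimates below show that $D$ is well defined and entire, and $D(E_0,w_0)\ne0$.

\emph{Growth.} We use singular values in the manner of \cite{Vo1,Vo2}. By \eqref{d}, $\mu_j(K_1)\le C(\xi+\xi^2)$ with $\xi=\la E\ra^{1/2}j^{-1/d}$. It follows that $\log\det(I+|K_1^p|)\le C\la E\ra^{d/2}$.

For $|x|<|y|$ the kernel of $R_0$ is
\[
\sum_{\ell\ge0}(|x||y|)^{1-n/2}\,\mathsf I_\alpha(\kappa|x|)\,\mathsf K_\alpha(\kappa|y|)\,\pi_\ell(x/|x|,y/|y|),\qquad\alpha=\ell+n/2-1.
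\]
Here $\pi_\ell$ projects onto the spherical harmonics of degree $\ell$, $\kappa^2=E$, and $\log\kappa$ is replaced by $w$ in the series for the Bessel function $\mathsf K_\alpha$. The power series give, uniformly in $\alpha$ and for $r$ in a compact subset of $(0,\infty)$,
\[
\big|\partial_r^j\big(\alpha!\,(\kappa r/2)^{-\alpha}\mathsf I_\alpha(\kappa r)\big)\big|\le Ce^{C|\kappa|}\quad(j=0,1),\qquad
\big|(\kappa r/2)^{\alpha}\mathsf K_\alpha(\kappa r)/\alpha!\big|\le C\la w\ra e^{C|\kappa|}.
\]
In the second expression the coefficient of $w$ is $O(|E|^\alpha)$ for $|E|\le1$. On the support of the kernel of $K_2$ we have $|x|/|y|\le\delta<1$. So the $\ell$th term of $K_2$ has rank $O(\la\ell\ra^{n-2})$ and norm at most $C\la w\ra e^{C|\kappa|}\la\ell\ra\delta^\ell$. Therefore
\[
\mu_j(K_2L)\le C\la w\ra\exp\big(C|\kappa|-cj^{1/(n-1)}\big).
\]
The inequality $|\det(I+A_1+A_2)|\le\det(I+|A_1|)\det(I+|A_2|)$ (see \cite{Si}) now gives
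\begin{equation}\label{Dg}
\log|D(E,w)|\le C\big(\la E\ra^{d/2}+\log^n(2+|w|)\big).
\end{equation}
Suppose next that $|E|\le\la w\ra^{-1/l}$. The terms of $w\,\partial_wK_2$ with $\ell\ge l$ have bounded total trace norm. Those with $\ell<l$ have total rank $O(l^{n-1})$ and norm $O(\la w\ra)$. The same inequality shows that $D$ satisfies (c).

\emph{Zeros.} Let $\chi_3\in C_c^\infty$ equal $1$ near $\{|x|\le\rho\}$. Applying $M(E)$ to $(-\Delta+E)\chi_3R_0(1-\chi_1)$ gives
\begin{equation}\label{MQ}
M(E)(1-\chi_1)=M(E)[\Delta,\chi_3]Q(E,w)\quad\text{on }\cH_\rho .
\end{equation}
Consequently, for every $c\in\C$,
\begin{equation}\label{Qc}
Q(E,w+c)=\big(I+c(1-\chi_0)M(E)[\Delta,\chi_3]\big)Q(E,w).
\end{equation}

Fix $\kappa_*\in\Lambda$, use $E$ as a coordinate near $E_*=\kappa_*^2$, and write $w(E)=\log\kappa$. Given a holomorphic Fredholm family $A(E)$, invertible in a punctured neighbourhood of $E_*$, let $\mathcal S(A)$ be the space of polar parts $v=\sum_{k=1}^Nv_k(E-E_*)^{-k}$ for which $Av$ is holomorphic. By the Gohberg--Sigal factorization \cite{GS}, $\dim\mathcal S(A)$ is finite and additive under products. It equals the order of the zero of $\det A$ when $A-I$ is of trace class. So $D(E,w(E))$ vanishes to order $\dim\mathcal S(I+K)+\dim\mathcal S(L)$.

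Consider the map $v\mapsto\operatorname{Res}_{E_*}Qv$ on $\mathcal S(I+K)$. Its range consists of the residues of $Rh$ with $h$ holomorphic. For $\rho$ large this range has dimension $m(\kappa_*)$. Since $(P+E)Qv$ is holomorphic, the Laurent coefficients $y_k$ of $Qv$ satisfy $y_{-k-1}=-(P+E_*)y_{-k}$ for $k\ge1$. Hence the kernel of the map is the space $\mathcal N$ of all polar parts $v$ for which $Qv$ is holomorphic. By \eqref{Qc}, $\mathcal N$ does not change when $w(E)$ is replaced by $w(E)+c$.

Thus $e(E_*)=\dim\mathcal N+\dim\mathcal S(L)$ depends only on $E_*$. The function $D(E,w(E))$ vanishes to order $m(\kappa_*)+e(E_*)$, and $D(E,w(E)+c)$ vanishes to order at least $e(E_*)$ for every $c$. In particular $(E-E_*)^{e(E_*)}$ divides $D$.

Let $E^{k_0}$ be the highest power of $E$ dividing $D$. Let $\Pi(E)$ be $E^{k_0}$ times the canonical product with zeros of order $e(E_*)$ at the points $E_*\ne0$. These are among the zeros of $D(\cdot,w_0)$, so $\Pi$ has order at most $d/2$. Put $F=D/\Pi$. Then $F$ is entire, $F(0,\cdot)\not\equiv0$, and (a) holds. By the minimum modulus theorem \cite{Le}, each large dyadic annulus contains a circle on which $|\Pi(E)|\ge\exp(-|E|^{d'/2})$. Now (b) follows from \eqref{Dg} and the maximum principle in $E$. The maximum principle on $|E|\le c\la w\ra^{-1/l}$ gives (c).

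\emph{The scattering matrix.} Put $\E f(\theta)=2^{-1/2}(2\pi)^{-n/2}\lambda^{n/2-1}\hat f(\lambda\theta)$, $\theta\in\mathbb S^{n-1}$. Stone's formula gives $M(-\lambda^2)=-2\E^*\E$. Evaluate the operators at $(-\lambda^2,w_-)$, where $R_0$ is outgoing. Recall that if a solution of $(P-\lambda^2)y=0$ equals $\E^*g-R_0f$ near infinity, with $f$ compactly supported, then $Sg=g-2\pi i\,\E f$. Taking $y=(1-\chi_0)\E^*g-Q(I+K)^{-1}[\Delta,\chi_0]\E^*g$ we find
\[
S-I=-2\pi i\,\E(1-\chi_1)(I+K)^{-1}[\Delta,\chi_0]\E^*.
\]
Replacing $w_-$ by $w_-+i\pi\tau$ adds $-2\pi i\tau[\Delta,\chi_0]\E^*\E(1-\chi_1)$ to $K$. Cyclicity of the determinant gives (d) for $D$, and hence for $F$.
\end{proof}

By (c) with $l=1$ and Cauchy's inequalities, the Taylor coefficients of $F$ in $E$ are polynomials in $w$. Let $q=F(0,\cdot)$. If $N_0$ is large, (c) also gives $|F/q-1|\le1/2$ for $|w|\ge N_0/2$ and $|E|\le(2+|w|)^{-N_0}$. In that region
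\begin{equation}\label{exp}
\log\frac{F(E,w)}{q(w)}=\sum_{k\ge1}r_k(w)E^k,\qquad |r_k(w)|\le(2+|w|)^{N_0k},
\end{equation}
with $r_k$ rational and singular only at the zeros of $q$. Together with (d) for $\tau=1$, this proves \eqref{low}. From now on $Y$ is formed with these $r_k$.

Set
\[
f(z)=F(e^{2z},z),\qquad U=\log|f|,\qquad G=f'/f,
\]
and list the zeros of $f$ with multiplicity as $z_j=\log\kappa_j$. None of them lies in
\[
\Omega=\{z:\Re z\le-N_0\log(2+|z|)\}.
\]
Let $U_J=\log|q|+\Re\sum_{k=1}^Je^{2kz}r_k(z)$. By \eqref{exp},
\begin{equation}\label{UJ}
|U(z)-U_J(z)|\le2e^{(2J+2)\Re z}(2+|z|)^{N_0(J+1)},\qquad z\in\Omega.
\end{equation}

\begin{lem}\label{loc}
Let $\mathbb D_z$ be the unit disc centred at $z\in\C$. For every $d'>d$,
\[
\|U\|_{L^2(\mathbb D_z)}+\#\{j:z_j\in\mathbb D_z\}\le C(1+e^{d'\Re z})\log^{n+2}(2+|z|).
\]
\end{lem}

\begin{proof}
Since $\Delta U=2\pi\sum\delta_{z_j}$, the Riesz decomposition reduces the claim to the same bound for $\|U\|_{L^1(\mathbb D_z)}$. If $\mathbb D_z\subset\Omega$, this follows from \eqref{UJ}. Otherwise put $z_*=-N_1\log(2+|z|)+i\Im z$. For a large fixed $N_1$ we have $z_*\in\Omega$, $\Re z_*\le\Re z$ and $U(z_*)\ge-C$.

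The disc $\mathbb D$ with centre $z_*$ and radius $\varrho=\Re(z-z_*)+1$ contains $\mathbb D_z$ and lies in $\Re\zeta\le\Re z+1$. Let $d<d''<d'$. By (b), on this disc
\[
U\le A:=C\big(1+e^{d''\Re z}+\log^n(2+|z|)\big).
\]
Subharmonicity gives $\int_{\mathbb D}(A-U)\le\pi\varrho^2(A+C)$. Since $\varrho\le\max(\Re z,0)+C\log(2+|z|)$, the bound follows.
\end{proof}

All our sums over resonances are computed by the next lemma. Fix $\beta\in C^\infty(\R;[0,1])$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{lem}\label{green}
Let $\varphi\in C_c^\infty(\R)$, $h(\zeta)=\int\varphi(s)e^{s\zeta}ds$ and $h_X(\zeta)=\beta(\Re\zeta-X)h(\zeta)$. Then
\begin{equation}\label{gr}
\sum_jh_X(z_j)+\la Y,\varphi\ra=I(X):=\frac1{2\pi}\int_{X<\Re\zeta<X+1}U\,\Delta h_X .
\end{equation}
Suppose instead that $\varphi(s)=\psi(s)e^{-sz}$ with $f(z)\ne0$, so that $h$ continues meromorphically as
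\[
h(\zeta)=\frac{\omega(z-\zeta)}{z-\zeta},\qquad\omega(\zeta)=\int\psi'(s)e^{-s\zeta}ds .
\]
Then, for $X>\Re z$, \eqref{gr} holds with $I(X)+G(z)$ on the right.
\end{lem}

\begin{proof}
Choose $b>0$ with $\varphi=0$ on $(-\infty,-b]$. In both cases $h$ decreases rapidly in vertical strips, and
\begin{equation}\label{hb}
|h(\zeta)|+|h'(\zeta)|\le C_N\la\zeta\ra^{-N}e^{-b\Re\zeta},\qquad\Re\zeta\ll0,
\end{equation}
for every $N$. Since $z_j\notin\Omega$, we have $e^{-\Re z_j}\le(2+|z_j|)^{N_0}$. So the sum converges absolutely, by Lemma~\ref{loc}.

Pair $\Delta U=2\pi\sum\delta_{z_j}$ with $h_X-h_{X'}$, where $X'\ll0$. This gives
\[
\sum_j(h_X-h_{X'})(z_j)=I(X)-I(X').
\]
In the second case $\omega(0)=1$, and the pole of $h$ adds $2\partial_\zeta U(z)=G(z)$ to the right side. It remains to prove that $I(X')\to\la Y,\varphi\ra$ as $X'\to-\infty$.

Take $J$ with $2J+2>b$. For $X'<\Re\zeta<X'+1$ we have
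\[
\|U-U_J\|_{L^1(\mathbb D_\zeta)}\le Ce^{(2J+2)X'}\la\zeta\ra^{C}.
\]
If $\mathbb D_\zeta\subset\Omega$, this is \eqref{UJ}. If not, then $e^{-X'}\le C\la\zeta\ra^{N_0}$, and the $L^1$ norms of $U$ and $U_J$ are polynomially bounded. In view of \eqref{hb}, replacing $U$ by $U_J$ changes $I(X')$ by $o(1)$.

The function $U_J$ is harmonic near the strip, and $2\partial_\zeta U_J=G_J:=\sum_{k\le J}e^{2k\zeta}g_k(\zeta)$. Integration by parts and Cauchy's theorem give
\[
\frac1{2\pi}\int U_J\,\Delta h_{X'}=\frac1{2\pi}\int_\R G_J(X'+iy)\,h(X'+iy)\,dy.
\]
By definition, $\la Y_k,e^{-s\zeta}\ra=g_k(\zeta)$ when $\Re\zeta\ll0$. By Parseval's formula the right side is therefore $\sum_{k\le J}\la Y_k(\cdot+2k),\varphi\ra=\la Y,\varphi\ra$.
\end{proof}

Let $X\to+\infty$ in Lemma~\ref{green}. If $\supp\varphi\subset(-\infty,-d)$, or if $\varphi=\psi e^{-sz}$, then for $\Re\zeta\gg0$ both $h$ and $h'$ are $O(\la\zeta\ra^{-N}e^{-p\Re\zeta})$ with some $p>d$. So $I(X)\to0$ by Lemma~\ref{loc}. We obtain an analogue of Newton's identities,
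\begin{equation}\label{newton}
\sum_j\kappa_j^s=-Y(s)\quad\text{in }\cD'((-\infty,-d)),
\end{equation}
and the partial fraction expansion
\begin{equation}\label{pf}
G(z)=\sum_j\frac{\omega(z-z_j)}{z-z_j}+\la Y,\psi(s)e^{-sz}\ra .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) By the spectral theorem, the resonances with $|\arg\kappa|\le\pi/2$ are the square roots of $-\mu$, for the nonzero eigenvalues $\mu$ of $P$, with the same multiplicities. Only finitely many lie in $|\arg\kappa|<\pi/2$, because $P\ge-C$ and $\Omega$ is free of zeros. Choose $c>1$ larger than all of these.

Let $\kappa=e^z$ with $|\kappa|\ge c$ and $|\arg\kappa|<\pi/2$. Then $|z-z_j|\ge\Re\kappa/(C|\kappa|)$ for all $j$. If $\supp\psi'\subset[-p_2,-p_1]$ with $p_1>d$, then for every $N$
\[
|\omega(z-z_j)|\le C_N|\kappa|^{p_2}\la z\ra^N\,\la z_j\ra^{-N}\big(|\kappa_j|^{-p_1}+|\kappa_j|^{-p_2}\big).
\]
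For large $N$ the right side is summable in $j$, by Lemma~\ref{loc} and because $z_j\notin\Omega$. Hence
\begin{equation}\label{poly}
\sum_j\Big|\frac{\omega(z-z_j)}{z-z_j}\Big|+\big|\la Y,\psi e^{-sz}\ra\big|\le C\frac{|\kappa|^C}{\Re\kappa}.
\end{equation}

The Laplace transform of $T_s^+=t_+^s/\Gamma(s+1)$ is $\kappa^{-s-1}$. So, for $\Re\kappa>|\kappa_j|$, the transform of $\int\psi(s)\kappa_j^sT_s^+ds$ is $\kappa^{-1}\omega(z-z_j)/(z-z_j)$. This function is holomorphic and polynomially bounded in $\Re\kappa\ge c$, so the transform can be inverted on the line $\Re\kappa=c$. Likewise $\la Y,\psi T_s^+\ra$ has transform $\kappa^{-1}\la Y,\psi e^{-sz}\ra$.

Let $\phi\in C_c^\infty(\R)$ be even. Put $\tilde\phi(\kappa)=\int e^{\kappa t}\phi(t)dt$ and $b(\kappa)=G(\log\kappa)/\kappa$. By \eqref{pf} and \eqref{poly},
\begin{equation}\label{brom}
\sum_j\la\nu_\psi(\kappa_j,\cdot),\phi\ra+\big\la Y,\psi(s)\la T_s,\phi\ra\big\ra=\frac1{\pi i}\int_{\Re\kappa=c}\tilde\phi(\kappa)\,b(\kappa)\,d\kappa,
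\end{equation}
and the series converges absolutely.

Move the line of integration to $\Re\kappa=0+$. Each negative eigenvalue $\mu$ contributes $2\tilde\phi(\sqrt{-\mu})=\la2\cos t\sqrt\mu,\phi\ra$. The boundary value $b(i\lambda+0)$ exists as a tempered distribution, by \eqref{poly} at infinity and \eqref{exp} near $0$. As $\tilde\phi$ is even, only its even part matters. We claim that
\begin{equation}\label{bv}
\frac1{2\pi}\big(b(i\lambda+0)+b(-i\lambda+0)\big)=\sigma'(|\lambda|)+\sum_{0<\mu\in\sigma_{\rm pp}(P)}\big(\delta(\lambda-\sqrt\mu)+\delta(\lambda+\sqrt\mu)\big).
\end{equation}
Away from $\lambda=0$ this follows from (d) with $\tau=1$. The $\delta$ terms come from the simple poles of $b$ at $\pm i\sqrt\mu$. Near $0$, $b$ is the derivative of $\log q(\log\kappa)+O(|\kappa|)$, whose boundary value is attained in $L^1$. So the left side of \eqref{bv} is the distributional derivative of $\operatorname{sgn}(\lambda)\sigma(|\lambda|)$, where $\sigma$ is normalized by $\sigma(0+)=0$. By \eqref{low} this function is absolutely continuous, so no term is supported at $0$.

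By \eqref{bv} and \eqref{BK}, the right side of \eqref{brom} equals $\la u-m(0),\phi\ra$. This proves \eqref{P1}.

\smallskip
(ii) By \eqref{newton} the resonances determine $Y$ on $(-\infty,-d)$. Between consecutive even integers $Y$ is an exponential polynomial. Let $2k>d$. Near $s=-2k$, subtract from $Y$ the analytic continuation of its restriction to the right of $-2k$. What is left is $Y_k(s+2k)$. This gives $g_k$, and then $r_k$, because $r'+2kr=0$ has no nonzero rational solution.

We therefore know, for $w$ in a disc far from the origin and $E$ small, the function
\[
\Theta(E,w)=\sum_{2k>d}r_k'(w)E^k=\partial_w\log\frac{F(E,w)}{q(w)}-\sum_{1\le k\le d/2}r_k'(w)E^k .
\]
For fixed $E$ it continues meromorphically to all $w\in\C$. The $r_k'$ have no residues, so the residues of $\Theta(E,\cdot)$ give the zeros and poles of $F(E,\cdot)/q$. By (b), $F(E,\cdot)$ has order zero. Hadamard's theorem then shows that these zeros and poles determine $\partial_w\log(F/q)$. Hence $r_k'$ is determined for every $k\ge1$, and $Y_k$ is determined up to a multiple of $\delta$.

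Subtracting the terms with $k\geq1$ from $Y$, on an interval in $(-\infty,-d)$ containing no even integer, leaves $Y_0=-\sum_{q(a)=0}e^{as}$. This determines the zeros of $q$ with their multiplicities. Since $T_{-2k}=0$ for $k\ge1$, (ii) follows.

\smallskip
(iii) For small $\kappa>0$, \eqref{MQ} gives
\[
(\partial_w\log F)(\kappa^2,\log\kappa)=\tr\big([\Delta,\chi_0]M(\kappa^2)[\Delta,\chi_3]R(\kappa)\big)=O\big(\kappa^{n-2}\|\chi R(\kappa)\chi\|\big)
\]
for a suitable cutoff $\chi$. By \eqref{exp} the left side is $(\deg q+o(1))/\log\kappa$. Since $P$ has finitely many negative eigenvalues, $\|R(\kappa)\|=O(\kappa^{-2})$. So $\deg q=0$ in both of the stated cases.

Now let $q$ be constant. Then $Y$ is supported in $\{-2,-4,\dots\}$. For a test function $\phi$ put $\varphi_\epsilon(s)=\psi(s)\eta_\epsilon(s)\la T_s,\phi\ra$. Then $\la Y,\varphi_\epsilon\ra$ is the last term of \eqref{P1} applied to $\phi$.

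Because $T_{-2k}=0$, we have $\|\varphi_\epsilon^{(j)}\|_{L^1}=O(\epsilon^{2-j})$. So the corresponding $h$ satisfies
\[
|h(\zeta)|+|h'(\zeta)|\le C\epsilon^2\la\epsilon\Im\zeta\ra^{-2},\qquad0\le\Re\zeta\le1 .
\]
By Lemma~\ref{loc}, both $I(0)$ and the sum of $|h(z_j)|$ over this strip are $O(\epsilon|\log\epsilon|^{n+2})$. Thus \eqref{gr} with $X=0$ gives
\begin{equation}\label{small}
\la Y,\varphi_\epsilon\ra=-\sum_{|\kappa_j|<1}\int\varphi_\epsilon(s)\kappa_j^s\,ds+o(1),\qquad\epsilon\to0.
\end{equation}
Inserting this in \eqref{P1} proves \eqref{P2}.
\end{proof}

To compare with \eqref{Zw}, let $t>0$ and $\pi/2<\theta<3\pi/2$, with $\theta\ne|\arg\kappa_j|$. Fold the line $\Re\kappa=c$ onto the contour $\gamma_\theta$ which comes in along $\arg\kappa=-\theta$ and leaves along $\arg\kappa=\theta$. This gives
\begin{equation}\label{fold}
\nu_\psi(\kappa_j,t)=\one_{|\arg\kappa_j|<\theta}\,e^{\kappa_jt}+\frac1{2\pi i}\int_{\gamma_\theta}e^{\kappa t}\,\frac{\omega(\log\kappa-z_j)}{\log\kappa-z_j}\,\frac{d\kappa}\kappa .
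\end{equation}
The integral is real analytic in $t$. Thus every resonance, on whichever sheet, makes an explicit contribution to the smooth terms of \eqref{Zw}.

Finally, we show that the last term of \eqref{P1} cannot be absorbed into a better kernel. \emph{There is no holomorphic map $k:\Lambda\to\cD'((0,\infty))$ such that $u'=\sum m(\kappa)k(\kappa)$ for $t>0$, with absolute convergence on test functions, for all planar $P$ satisfying \eqref{bb}.}

Indeed, a point interaction in $\R^2$ has a single resonance, at $\kappa=e^a$ with $a\in\R$ arbitrary, and $\det S=(w_+-a)/(w_--a)$; see \cite[Chapter I.5]{AGHH}. For it, \eqref{P1} reduces to $u=m(0)+\nu(e^a|t|)$. (Volterra's function also appears in the heat kernel of this operator \cite{ABD}.) So necessarily $k(\kappa)=\partial_t\nu(\kappa t)$. But for $\phi\in C_c^\infty((0,\infty))$ and $|\kappa|\geq2$,
\[
\la\partial_t\nu_\psi(\kappa,\cdot)-k(\kappa),\phi\ra=\int_{-\infty}^0\psi(s)\kappa^s\frac{\la t^{s-1},\phi\ra}{\Gamma(s)}\,ds=-\frac{\la t^{-1},\phi\ra}{(\log\kappa)^2}+O(|\log\kappa|^{-3}).
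\]
The exterior of a disc has at least $r^2/C$ resonances of modulus at most $r$ on the first nonphysical sheet \cite{Ch17}. So the sum of $|\log\kappa_j|^{-2}$ diverges, while the series in \eqref{P1} converges absolutely. Choosing $\phi$ with $\la t^{-1},\phi\ra\neq0$ gives a contradiction.

\section{Applications}\label{s:app}

Christiansen \cite{Ch19} proved that two real, bounded, compactly supported potentials with the same resonances have the same scattering determinant, under an extra hypothesis when $n=4$. The next result holds for all black boxes, needs no such hypothesis, and recovers the individual phase shifts.

\begin{thm}\label{inv}
Let $n$ be even, and let two operators satisfying \eqref{bb} have the same resonances in $\Lambda$, with multiplicities. Then for every $\lambda>0$ their scattering matrices have the same eigenvalues different from $1$, with multiplicities. If $n\ge6$, it is enough that the resonances agree in $\{0<|\kappa|<\delta\}$ for one $\delta>0$.
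\end{thm}

\begin{proof}
Take a common $d$ in \eqref{d}. The proof of Theorem~\ref{main}(ii) shows that $\partial_w\log F$ is the same for both operators. By Proposition~\ref{F}(d) and continuity in $\lambda$, so is $\det(I+\tau(S(\lambda)-I))$. The zeros of this function of $\tau$ give the eigenvalues.

If $n\ge6$, then $q$ is constant and the $g_k$ are polynomials. The proof of \eqref{small} applies equally with $|\kappa_j|<\delta$ in place of $|\kappa_j|<1$, and with $\varphi_\epsilon=(s+2k)^j\eta((s+2k)/\epsilon)$, $j\ge1$. So the resonances with $|\kappa|<\delta$ determine every nonconstant coefficient of every $g_k$. They therefore determine all the $r_k'$, and hence $\partial_w\log F$.
\end{proof}

We turn to lower bounds. Let $N(r,a)$ be the number of resonances with $|\kappa|\le r$ and $|\arg\kappa|\le a$, counted with multiplicity. For $P=-\Delta+V$, Vodev \cite{Vo1,Vo2} proved that
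\begin{equation}\label{Vo}
N(r,a)\le Ca\big(r^n+(\log a)^n\big),\qquad r,a>1.
\end{equation}
The exponent $n$ is known to be attained for potentials of fixed sign \cite{Ch15} and for generic potentials \cite{CH10,Cu}. For an arbitrary real $V$, the lower bounds of \cite{SB,Chen,Ch19} count the resonances with $1/r<|\kappa|<r$ and $|\arg\kappa|<\log r$. They give slightly fewer than $\log r$ of them, along a sequence of radii. The following theorem gives at least $c(\log r)^2$ in that region for all large $r$. It shows that \eqref{Vo} is sharp for every nonzero real $V$.

\begin{thm}\label{lower}
Let $n$ be even, $p\ge n$, and $P=-\Delta+V$ with $0\ne V\in L^\infty_{\rm comp}(\R^n;\R)$. Then there is $C$ such that
\[
ar^n/C\le N(r,a)\le Car^n\qquad\text{for } r\ge C,\quad r^n\le a\le r^p .
\]
\end{thm}

The count is over many sheets; we prove nothing about a single sheet.

\begin{proof}
The upper bound is \eqref{Vo}. For the lower bound we use Proposition~\ref{F} with $d=n$. Below, $\lambda$ is a large parameter and the constants are independent of it.

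\emph{Step 1: many phase shifts.} We have $A:=S(\lambda)-I=-2\pi i\,\E(V-VRV)\E^*$, where $R$ is the outgoing resolvent. The standard estimates, recalled in \cite{Ch19}, are
\[
\|\E\chi\|=O(\lambda^{-1/2}),\qquad\|\E\chi\|_{\rm HS}=O(\lambda^{n/2-1}),\qquad\|\chi R\chi\|=O(\lambda^{-1}).
\]
They give $\|A\|\le C/\lambda$, $\|A\|_{\rm tr}\le C\lambda^{n-2}$ and $\|\E VRV\E^*\|_{\rm HS}=O(\lambda^{(n-5)/2})$.

The kernel of $\E V\E^*$ is a constant times $\lambda^{n-2}\hat V(\lambda(\theta-\theta'))$. Fix a closed ball on which $\hat V\neq0$. The pairs $(\theta,\theta')$ for which $\lambda(\theta-\theta')$ lies in this ball have measure at least $c\lambda^{1-n}$. Hence $\|A\|_{\rm HS}^2\ge c\lambda^{n-3}$. Since $A$ is normal, the three bounds on $A$ show that it has $J\ge c\lambda^{n-1}$ eigenvalues of modulus at least $c/\lambda$.

Write $\det(I+\tau A)=\sum e_j\tau^j$. By Jensen's formula its maximum on $|\tau|=\lambda^2$ is at least $(c\lambda)^J$. So for some $j$,
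\[
|e_j|(2\lambda^2)^j\ge\tfrac12(c\lambda)^J\ge1.
\]
As $|e_j|\le\exp\|A\|_{\rm tr}$, this $j$ satisfies $j\ge J/3\ge c\lambda^{n-1}$.

\emph{Step 2: $F$ is large on average.} By \eqref{Dg} and the minimum modulus theorem, each interval $[\varrho,2\varrho]$, $\varrho\gg1$, contains a $\lambda$ for which (d) holds and $|D(-\lambda^2,w_0)|\ge e^{-C\lambda^n}$. Fix such a $\lambda$. By (d) and the bound on $\|A\|_{\rm tr}$, also $|D(-\lambda^2,w_-)|\ge e^{-C\lambda^n}$.

Let $H(E)$ be $(2\lambda^2)^j$ times the coefficient of $\tau^j$ in $F(E,w_-+i\pi\tau)$. By Cauchy's inequality,
\[
|H(E)|\le F^*(E):=\max_{|w|\le7\lambda^2}|F(E,w)|.
\]
We have $\log|\Pi H|\le C\lambda^n$ on $|E|\le2\lambda^2$ by \eqref{Dg}, and $\log|\Pi H|\ge-C\lambda^n$ at $E=-\lambda^2$ by Step 1. By Poisson's inequality, the mean of $\log|\Pi H|$ over $|E|=2\lambda^2$ is at least $-C\lambda^n$. By Jensen's formula, the mean of $\log|\Pi|$ over that circle is at most $C\lambda^n$. So the mean of $\log|H|$ is at least $-C\lambda^n$.

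Next apply (c) and Cauchy's inequality on a circle of radius comparable to $|E|^{-l}$. This gives $H(E)=O(|E|^{l(j-Cl^{n-1})})$ as $E\to0$, for each $l$. Taking $l$ to be the integer part of a small multiple of $\lambda$, we see that $H$ vanishes at $0$ to order at least $c\lambda^n$. By Jensen's formula there is a constant $C_0>2$ such that
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}\log F^*(\varrho e^{i\theta})\,d\theta\ge\lambda^n\qquad\text{for }\varrho\ge C_0^2\lambda^2 .
\end{equation}

\emph{Step 3: restriction to $E=e^{2w}$.} Let $X=\log(C_0\lambda)$ and $\lambda^n\le a\le\lambda^{p+1}$, and put
\[
\mathcal R=\{z:X\le\Re z\le X+1,\ |\Im z|\le a\}.
\]
For $E=e^{2z}$ with $z\in\mathcal R$ and $\Pi(E)\ne0$, set
\[
Z(E)=\lambda^{-1}\big(C\lambda^n-\log|\Pi(E)F^*(E)|\big).
\]
By \eqref{Dg} we can take $C$ so large that $Z\ge\lambda^{n-1}$. The circular means of $\log|\Pi|$ increase with the radius. So by \eqref{mean} the circular means of $Z$ are $O(\lambda^{n-1})$.

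Choose $w_*$ with $|w_*|\le7\lambda^2$ and $|F(E,w_*)|=F^*(E)$. By \eqref{Dg} and Jensen's formula, $F(E,\cdot)$ has at most $Ck^nZ(E)$ zeros $w_l$ with $|w_l-w_*|\le e^{k\lambda}$, for $k=1,2,\dots$. By Hadamard's theorem,
\[
F(E,w)=F(E,w_*)\prod_l\frac{w-w_l}{w_*-w_l}.
\]
Let $|w|\le2a$ be at distance at least $1$ from all the $w_l$. Then every factor has modulus at least $1/(Ca)$. The factors with $|w_l-w_*|>e^{k\lambda}$ are $1+O(ae^{-k\lambda})$. Hence
\begin{equation}\label{good}
\log|F(E,w)|\ge\log F^*(E)-CZ(E)\log\lambda .
\end{equation}

The points $z$ with $e^{2z}=E$ are spaced $\pi$ apart. So \eqref{good} holds with $w=z$ for all but $CZ(E)$ of those in $\mathcal R$. The exceptional points, for all $E$ together, lie in a set $\mathcal B\subset\mathcal R$ of area $O(\lambda^{n-1})$. Lemma~\ref{loc} gives $\|U\|_{L^2(\mathcal R)}\le Ca^{1/2}\lambda^{n+1/4}$, and (b) gives $\log F^*\le C\lambda^{n+1/4}$. Since $a\ge\lambda^n$, the integrals of $|U|$ and $\log^+F^*$ over $\mathcal B$ are $O(a\lambda^{n-1/4})$.

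Fix nonnegative $b_1\in C_c^\infty((0,1))$ and $b_2\in C_c^\infty((-1,1))$, each of integral $1$. The functions $\log F^*(e^{2z})$ and $Z(e^{2z})$ are $\pi$-periodic in $\Im z$. So \eqref{mean} and \eqref{good} give
\begin{equation}\label{big}
\iint U(x+iy)\,b_1(x-X)\,b_2(y/a)\,dx\,dy\ge(1-o(1))\,a\lambda^n .
\end{equation}

\emph{Step 4: counting.} Let $b_0(x)=(1-\beta(x))\int(x'-x)_+\,b_1(x'-X)\,dx'$. This function is supported in $[0,X+1]$. It satisfies $0\le b_0\le(X+1-x)_+$, and $b_0''=b_1(x-X)$ for $x\ge1$.

Pair $\Delta U=2\pi\sum\delta_{z_j}$ with $b_0(x)b_2(y/a)$. By Lemma~\ref{loc}, the part of $b_0''$ in $0\le x\le1$ contributes $O(a\log^{n+3}\lambda)$, and the term containing $b_2''$ contributes $O(\lambda^{n+1}/a)$. So \eqref{big} yields
\[
\int_0^{X+1}N(e^x,a)\,dx\ge c\,a\lambda^n .
\]
By \eqref{Vo}, the interval $[0,X-C_1]$ contributes at most $\frac12c\,a\lambda^n$ if $C_1$ is a large constant. Hence $N(eC_0\lambda,a)\ge c'a\lambda^n$. Given $r$, it remains to choose $\lambda$ in Step 2 with $r/2\le eC_0\lambda\le r$.
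\end{proof}

\end{document}
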